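\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title{Triangular homotopy lifting, limits of nilpotents, and quasidiagonal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the norm closure of the nilpotent elements of an arbitrary II$_1$ factor. An operator $T$ belongs to it if and only if the Fuglede--Kadison determinant of $T-z$ is at least $|z|$ for every $z$, with equality off the spectrum of $T$. The nilpotents come from slowly varying weighted shifts, or alternatively from a triangular version of Shulman's homotopy lifting construction, and the passage to non-normal operators rests on a dimension-free approximation theorem. We also obtain the following results:
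\begin{itemize}
\item For each $\epsilon>0$ there is one polynomial $p_\epsilon\ne0$ such that every contractive matrix, of any size, is within $\epsilon$ of a matrix annihilated by $p_\epsilon$;
\item Every quasidiagonal operator is a norm limit of algebraic quasidiagonal operators, which answers a question of Davidson, Herrero and Salinas;
\item In a II$_1$ factor, every operator whose Brown measure is concentrated at $0$ is a norm limit of nilpotents.
\end{itemize}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The seventh of Halmos's ten problems \cite{Halmos} asks whether every quasinilpotent operator is a norm limit of nilpotents. It led to the theorem of Apostol, Foia\c s and Voiculescu \cite{AFV}, which describes the closure of the nilpotents in $B(H)$ in terms of spectra and Fredholm indices.

In a II$_1$ factor there is no index, but the trace creates new obstructions. Skoufranis \cite{Sk} studied the problem for normal elements of von Neumann algebras and solved it in types I and III. In type II$_1$ he gave obstructions and examples (see also Hadwin \cite{Hadwin}), and left the characterization open. To our knowledge none has been found since, even for normal operators.

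We solve the problem for all operators in all II$_1$ factors. Let $\Delta$ be the Fuglede--Kadison determinant.

\medskip
{\bf Theorem.} {\it (Theorem \ref{main}) An element $T$ of a II$_1$ factor $\M$ is a norm limit of nilpotent elements of $\M$ if and only if
$$\Delta(T-z)\ge |z| \text{ for all } z\in\C,\quad\text{and}\quad \Delta(T-z)=|z| \text{ for all } z\notin\sigma(T).$$}

One step of the proof can be phrased using a principle from Shulman's paper \cite{Sh}: an approximation problem can be read as a lifting problem, and homotopies can be lifted. The mechanism there is that cones and mapping cylinders are presented by homogeneous relations, and that such relations survive when the generators are cut down by a quasicentral approximate unit (see also \cite{LS}). For the ideal of sequences of matrices tending to zero in the $2$-norm, this turns tracial approximations into norm approximations.

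An arbitrary cut-down destroys nilpotency. We show that the cutting can be done inside the upper triangular matrices.

\medskip
{\bf Theorem.} {\it (Theorem \ref{lifting}) If strictly upper triangular contractions satisfy finitely many homogeneous $\ast$-polynomial relations asymptotically in the $2$-norm, then they are asymptotically equal in the $2$-norm to strictly upper triangular contractions that satisfy these relations up to $\epsilon$ in the operator norm.}
\medskip

We apply this to the relation of normality and compose with analytic discs, regarded as holomorphic null-homotopies. This proves the main theorem for normal operators ({\bf Theorem \ref{normal}}). For this particular relation the lifts can also be written down as slowly varying weighted shifts, a device that goes back to Hedlund and Berg \cite{Hedlund, Berg}.

To reduce the general case to the normal one we need a substitute for the Schur triangular form with finitely many blocks. Its proof is variational and does not use lifting.

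\medskip
{\bf Theorem.} {\it (Theorem \ref{algebraic}) For each $\epsilon>0$ there is a polynomial $p_\epsilon\ne 0$ such that every contraction in a tracial von Neumann algebra is within $\epsilon$ of an element $A$ with $p_\epsilon(A)=0$.}
\medskip

Since $p_\epsilon$ does not depend on the algebra, this settles a second problem. Davidson, Herrero and Salinas \cite{DHS} asked whether every quasidiagonal operator is a limit of algebraic quasidiagonal operators. By Voiculescu \cite{V} it is a limit of algebraic operators, but algebraic operators need not be quasidiagonal. By Szarek \cite{Sz} it need not be a limit of block-diagonal operators with blocks of bounded size. N. Brown's theorem \cite{NB} gives a positive answer when the operator generates an exact C*-algebra. Marcoux and Zhang \cite{MZ} reformulated the question and recorded it as open.

\medskip
{\bf Theorem.} {\it (Theorem \ref{DHS}) Every quasidiagonal operator is a norm limit of algebraic block-diagonal operators.}
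\medskip

Finally, Halmos's question has a positive answer in II$_1$ factors in a strong form. It suffices that the Brown measure, rather than the spectrum, be concentrated at $0$ ({\bf Corollary \ref{examples}}).

\section{Preliminaries}

Throughout, $\M$ is a von Neumann algebra with a faithful normal tracial state $\tau$. Corners carry their normalized traces. Since $\M$ is finite, we take the partial isometry in a polar decomposition to be unitary. We write $\Nil$ for the set of nilpotent elements of the algebra under discussion. Its closure $\overline{\Nil}$ is invariant under similarity. It also contains every upper triangular operator matrix, with finitely many blocks, whose diagonal blocks are limits of nilpotents.

An element is algebraic if and only if it has such a triangular form with scalar diagonal blocks. We call it {\it diagonalizable} if its minimal polynomial has simple roots. For $K\subset \C$ we put $K_r=\{z:\dist(z,K)<r\}$, and $D(z,r)$ denotes an open disc.

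\medskip
{\bf Determinants and Brown measures.}
\medskip

Put $L(x)=\log\Delta(x)=\inf_{\eta>0}\frac12\tau(\log(x^*x+\eta))$ and $u_x(z)=L(x-z)$. We use the following standard facts \cite{LB}.

\begin{itemize}
\item[(D1)] $L(xy)=L(x)+L(y)$. On bounded sets $L$ is upper semicontinuous for convergence of $\ast$-moments. It is continuous on bounded sets of invertible elements with uniformly bounded inverses.
\item[(D2)] The function $t\mapsto L(x+ty)$ is subharmonic or identically $-\infty$. It is harmonic where $x+ty$ is invertible.
\item[(D3)] There is a unique probability measure $\mu_x$ on $\sigma(x)$, the Brown measure, with $u_x(z)=\int\log|z-w|\,d\mu_x(w)$ for all $z$. For normal $x$ it is the spectral distribution. If a projection $e$ is invariant for $x$, then $\mu_x=\tau(e)\mu_{exe}+\tau(1-e)\mu_{(1-e)x(1-e)}$.
\end{itemize}

For a compactly supported probability measure $\nu$ put $u_\nu(z)=\int\log|z-w|\,d\nu(w)$ and $g_\nu(z)=u_\nu(z)-\log|z|$. Then $\nabla^2g_\nu=2\pi(\nu-\delta_0)$ as distributions. We write $g_x$ for $g_{\mu_x}$. The condition in the main theorem reads
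\begin{equation}\tag{J}
u_T(z)\ge\log|z| \text{ on } \C,\qquad u_T(z)=\log|z| \text{ off } \sigma(T).
\end{equation}
We say that a measure $\nu$ satisfies (J) if this holds for $u_\nu$, with $\supp\nu$ in place of $\sigma(T)$.

\begin{lemma}\label{connected}
If $T$ satisfies (J), then $\sigma(T)$ is connected and contains $0$. The same is true for the support of a measure satisfying (J).
\end{lemma}
\begin{proof}
If $T$ were invertible, (J) would give $L(T)=-\infty$, which is impossible. Let $K'$ be a clopen subset of $\sigma(T)$ with $0\notin K'$. Take $\phi\in C_c^\infty(\C)$ equal to $1$ near $K'$ and to $0$ near $\sigma(T)\setminus K'$. Then $2\pi\mu_T(K')=\int g_T\nabla^2\phi=0$. By (D3), $\mu_T(K')$ is the trace of the range projection of the Riesz idempotent for $K'$. So $K'$ is empty. For a measure $\nu$, apply this to the identity function in $L^\infty(\nu)$.
\end{proof}

{\bf Matching of measures.}
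\medskip

Let $W_\infty(\mu,\nu)$ be the infimum of those $d$ for which $\mu$ and $\nu$ have a coupling supported in $\{(z,w):|z-w|\le d\}$.

\begin{itemize}
\item[(M)] Let $N$ be a normal element with finite spectrum in a II$_1$ factor, and let $W_\infty(\mu_N,\nu)<d$. Then there is a normal $N'$ with $\mu_{N'}=\nu$ and $\|N-N'\|<d$.
\end{itemize}
Indeed, on each eigenspace of $N$ one takes a normal element having the corresponding conditional distribution. Recall also that two normal elements of a II$_1$ factor with the same distribution are approximately unitarily equivalent in norm.

\begin{lemma}\label{matching}
Let $\nu$ be a probability measure with compact connected support $S$, and let $\eta>0$. If $\nu_n$ are probability measures on $S_\eta$ and $\nu_n\to\nu$ weakly, then $W_\infty(\nu_n,\nu)\le9\eta$ for large $n$.
\end{lemma}
\begin{proof}
Choose finitely many $s_i\in S$ such that the discs $D(s_i,\eta)$ cover $S$. Take a continuous partition of unity $(\psi_i)$ on $\overline{S_\eta}$ with $\psi_i(s_i)>0$ and $\psi_i=0$ off $D(s_i,3\eta)$. Moving $\psi_i\nu$ and $\psi_i\nu_n$ to the point $s_i$ costs at most $3\eta$ each. The weights $\nu(\psi_i)$ are positive, and $\nu_n(\psi_i)\to\nu(\psi_i)$. The graph joining points $s_i$ at distance less than $3\eta$ is connected. The difference of the two weight vectors is therefore the boundary of a flow on a spanning tree, and this flow tends to $0$. For large $n$ the outflow at each vertex is less than its weight, so no mass has to cross more than one edge.
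\end{proof}

\section{A triangular version of homotopy lifting}

Let $J\lhd\prod M_n$ be the ideal of sequences tending to $0$ in the normalized $2$-norm. Let $\mathcal T\subset\prod M_n$ consist of the sequences of upper triangular matrices. The next lemma says that a quasicentral approximate unit of $J$ can be found arbitrarily close to $\mathcal T$. Its first step imitates the classical construction of peak functions by harmonic conjugation (cf.\ \cite{Ueda}).

\begin{lemma}\label{unit}
Let $\mathcal F\subset\prod M_n$ and $\mathcal G\subset J$ be finite, and let $\epsilon>0$. There are a positive contraction $u\in J$ and a contraction $y\in\mathcal T$ with $1-y\in J$ such that
$$\|y-(1-u)\|<\epsilon,\qquad \|[u,x]\|<\epsilon,\qquad \|a(1-u)\|<\epsilon$$
for all $x\in\mathcal F$ and $a\in\mathcal G$.
\end{lemma}
\begin{proof}
The set $\mathcal C=\{c\in J\cap\mathcal T:\|1-c\|\le1\}$ is convex and bounded. We first show that it contains a right approximate identity for $J$.

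Let $f=(f_n)\in J$ be positive. Let $F_n$ be the diagonal part of $f_n$ plus twice its strictly upper triangular part. Then $\re F_n=f_n$ and $\|F_n\|_2\le2\|f_n\|_2$. So $y_n=(1+F_n)^{-1}$ is an upper triangular contraction, and $\|1-y_n\|_2=\|F_ny_n\|_2\to0$. Thus $1-y\in\mathcal C$, where $y=(y_n)$. Moreover
$$y_n^*f_ny_n\le\re\big(y_n^*(1+F_n)y_n\big)=\re y_n^*\le1.$$
If $f=k\sum a^*a$, the sum being over any finite subset of $J$, we get $\|ay\|\le k^{-1/2}$ on this subset, as required.

It follows that $1_{J^{**}}$ is in the weak$^*$ closure of $\mathcal C$. It is also in the weak$^*$ closure of the positive contractions of $J$. Hence $0$ is in the weak closure of the convex set of tuples
$$\big(c-u,\ ([u,x])_{x\in\mathcal F},\ (a-au)_{a\in\mathcal G}\big),\qquad c\in\mathcal C,\quad u\in J,\quad 0\le u\le1.$$
By the Hahn--Banach theorem it is in the norm closure. Take a tuple of norm less than $\epsilon$ and put $y=1-c$.
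\end{proof}

A $\ast$-polynomial is {\it homogeneous} if all its monomials have the same degree $r\ge1$. Without the triangularity, the next theorem is the lifting of homogeneous relations from \cite{LS, Sh}. The homotopy being lifted is $t\mapsto t\mathbf x$.

\begin{theorem}\label{lifting}
Let $\mathbf x=(x_1,\dots,x_d)$ be strictly upper triangular contractions in $\prod M_n$, and let $p_1,\dots,p_l$ be homogeneous $\ast$-polynomials with $p_j(\mathbf x)\in J$. For each $\epsilon>0$ there are strictly upper triangular contractions $\mathbf x'=(x_1',\dots,x_d')$ with $x_i'-x_i\in J$ and $\|p_j(\mathbf x')\|<\epsilon$ for all $i,j$.
\end{theorem}
\begin{proof}
Apply Lemma \ref{unit} to $\mathcal F=\{x_i\}$ and $\mathcal G=\{p_j(\mathbf x)\}$ with tolerance $\delta$, and put $x_i'=x_iy$. These are strictly upper triangular contractions and $x_i'-x_i\in J$. If $p_j$ has degree $r$, then up to errors $O(\delta)$
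$$p_j(\mathbf x')\approx p_j(\mathbf x(1-u))\approx p_j(\mathbf x)(1-u)^r\approx0.\qedhere$$
\end{proof}

Let $m_{\mathbb T}$ be the Haar measure on the unit circle.

\begin{corollary}\label{shift}
There are nilpotent contractive matrices $Q_k$ and normal contractive matrices $Y_k$ such that $\|Q_k-Y_k\|\to0$ and $\mu_{Y_k}\to m_{\mathbb T}$ weakly.
\end{corollary}
\begin{proof}
The nilpotent Jordan blocks converge in $\ast$-moments to a Haar unitary, and they satisfy $x^*x-xx^*=0$ modulo $J$. Apply Theorem \ref{lifting} with $\epsilon=1/k$, and let $Q_k$ be a sufficiently late coordinate of the lift. Then $Q_k$ converges in $\ast$-moments to a Haar unitary and $\|[Q_k,Q_k^*]\|\to0$. By Lin's theorem \cite{Lin}, the distance from $Q_k$ to the normal contractions tends to $0$.
\end{proof}

\section{An application: Normal operators}

We will push the matrices of Corollary \ref{shift} forward along the analytic discs supplied by the following result.

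\begin{theorem}\label{discs} (Bu--Schachermayer \cite{BS}; see also Poletsky \cite{Pol})
Let $\Omega\subset\C$ be a connected open set containing $0$. Let $\nu$ be a probability measure with compact support in $\Omega$ such that $\psi(0)\le\int\psi\,d\nu$ for all subharmonic $\psi$ on $\Omega$. Then $\nu$ is a weak limit of measures $f_*m_{\mathbb T}$, where $f$ is holomorphic near the closed unit disc $\overline{\mathbb D}$, $f(\overline{\mathbb D})\subset\Omega$ and $f(0)=0$.
\end{theorem}

\begin{theorem}\label{normal}
A normal element $N$ of a II$_1$ factor that satisfies (J) belongs to $\overline{\Nil}$.
\end{theorem}
\begin{proof}
Put $\nu=\mu_N$ and $S=\sigma(N)=\supp\nu$, and let $\eta>0$. By Lemma \ref{connected}, $\Omega=S_\eta$ is connected and contains $0$. If $\psi$ is smooth and subharmonic near $S$, then
$$\int\psi\,d\nu-\psi(0)=\frac1{2\pi}\int_S g_\nu\nabla^2\psi\ge0.$$
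By mollification the inequality holds for all subharmonic $\psi$ on $\Omega$. So Theorem \ref{discs} applies.

For a disc $f$ as in that theorem, $f(Q_k)$ is nilpotent and $\|f(Q_k)-f(Y_k)\|\to0$. The measures $\mu_{f(Y_k)}$ are supported in $\Omega$ and converge to $f_*m_{\mathbb T}$. By Lemma \ref{matching} we can choose $f$ and then $k$ so that
$$\|f(Q_k)-f(Y_k)\|<\eta,\qquad W_\infty(\mu_{f(Y_k)},\nu)\le9\eta.$$
Embed the matrix algebra unitally into the factor. By (M), some normal element with distribution $\nu$ is within $11\eta$ of $\Nil$. It is approximately unitarily equivalent to $N$, so $\dist(N,\Nil)\le11\eta$.
\end{proof}

A diagonalizable element is similar to a normal one, but the similarity may be badly conditioned. The next estimate does not depend on it.

\begin{proposition}\label{diagonalizable}
Let $A$ be a diagonalizable element of a II$_1$ factor. Let $\nu$ be a probability measure satisfying (J) that has a continuous density, positive on $\sigma(A)$. Then $\dist(A,\Nil)\le W_\infty(\mu_A,\nu)$.
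\end{proposition}
\begin{proof}
Fix $d>W_\infty(\mu_A,\nu)$. Write $\mu_A=\sum_{i=1}^s m_i\delta_{\lambda_i}$ with $0<m_1\le\dots\le m_s$. By (M) and Theorem \ref{normal}, in any corner a normal element with distribution $\mu_A$ is within $d$ of $\Nil$. In particular we may assume that $s\ge2$.

\medskip
{\it Step 1: Splitting off normal blocks.} By (D3), the projection $e_i$ onto $\ker(A-\lambda_i)$ has trace $m_i$. Choose inductively projections
$$w_i\le e_i\wedge(1-w_1-\dots-w_{i-1}),\qquad\tau(w_i)=m_i/s.$$
This is possible because the meet has trace at least $m_i-(i-1)m_i/s$. Then $w=\sum w_i$ is invariant for $A$ and has trace $1/s$, and $Aw=\sum\lambda_iw_i$ is normal with distribution $\mu_A$. The compression of $A$ to $1-w$ is again diagonalizable with Brown measure $\mu_A$, by (D3).

The same construction for the adjoint splits off a normal block in the lower right corner. Do this $n$ times, starting with the compression to $1-w$. We get a triangular form of $A$ with diagonal blocks
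$$Aw,\quad rAr,\quad N_n,\quad\dots,\quad N_1.$$
All blocks have Brown measure $\mu_A$, the $N_j$ are normal, and $\tau(r)=(1-1/s)^{n+1}$. It remains to show that, for large $n$, the restriction $B$ of $A$ to $w+r$ is within $d$ of $\Nil$.

\medskip
{\it Step 2: Absorbing the remainder.} The range projection of $w_iAr$ has trace at most $\tau(r)$. For large $n$ we can enlarge it to a projection $w_i'\le w_i$ of trace $\tau(r)m_i/m_1$. Then $w-\sum w_i'$ reduces $B$. So $B=N\oplus R$, where $N$ is normal, $R$ is diagonalizable, and both have Brown measure $\mu_A$. The relative trace $\beta$ of the second summand tends to $0$ as $n\to\infty$.

Fix $\rho<d$, independent of $n$, such that the closed discs of radius $\rho$ about the $\lambda_i$ are disjoint and the density of $\nu$ is positive on them. Let $\kappa_i$ be the uniform distributions on these discs, and let $\kappa=\sum m_i\kappa_i$. Put $R$ in triangular form with diagonal $\lambda_1,\dots,\lambda_s$, and replace the $i$-th diagonal block by a normal element with distribution $\kappa_i$. The result $R'$ satisfies $\|R-R'\|\le\rho$. Its diagonal blocks have disjoint spectra, so $R'$ is similar to a normal element with distribution $\kappa$.

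For small $\beta$, the measure $\nu_\beta=(\nu-\beta\kappa)/(1-\beta)$ is positive, and $W_\infty(\mu_A,\nu_\beta)<d$ by Lemmas \ref{connected} and \ref{matching}. By (M) there is a normal $N'$ with distribution $\nu_\beta$ and $\|N-N'\|<d$. Now $N'\oplus R'$ is within $d$ of $B$ and is similar to a normal element with distribution $\nu$. By Theorem \ref{normal} it lies in $\overline{\Nil}$.
\end{proof}

\section{Approximation by algebraic elements}

In this section $\M$ need not be a factor, and it may be a matrix algebra. The point of the first lemma is the square root. It allows $m$ holes of radius about $1/\sqrt m$ to be opened in the spectrum, and for large $m$ such holes cover a given curve.

\begin{lemma}\label{holes}
Let $T\in\M$, $z_1,\dots,z_m\in\C$ and $\theta>0$. There is $S\in\M$ with $\|S-T\|\le2\theta$ such that all $S-z_j$ are invertible and
$$\|(S-z_j)^{-1}\|\le3\sqrt m/\theta.$$
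\end{lemma}
\begin{proof}
Put $r=\theta/\sqrt m$ and $\eta=r/20$. The ball $\mathcal B=\{S:\|S-T\|\le3\theta\}$ is complete for $\|\cdot\|_1$. On it consider
$$\Phi(S)=r^2\sum_{j=1}^mL(S-z_j)-\tfrac12\|S-T\|_2^2.$$
This function is bounded above and upper semicontinuous for $\|\cdot\|_1$. It is finite at $T+z$ for almost every small $z$. By Ekeland's variational principle \cite{Ek} there is $S\in\mathcal B$ such that $\Phi(S)>-\infty$ and
\begin{equation}\label{ekeland}
\Phi(S')\le\Phi(S)+\eta\|S'-S\|_1,\qquad S'\in\mathcal B.
\end{equation}
(In a matrix algebra one can take a maximizer of $\Phi$.)

\medskip
{\it Claim 1:} Let $x,v\in\M$, let $p$ be a projection with $v=vp$, and let $c>0$. The mean of $L(x+tv)$ over the circle $|t+c|=c/2$ is at least $L(x)-\tau(p)\log3$.

{\it Proof of Claim 1:} Suppose first that $x$ is invertible, and put $y=x^{-1}v$. Then $L(x+tv)-L(x)=\int\log|1+tw|\,d\mu_y(w)$. The mean of the integrand over the circle is
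$$\log\max\{|1-cw|,\ c|w|/2\}\ge-\log3,$$
and it is $0$ at $w=0$. Since $y(1-p)=0$, (D3) gives $\mu_y(\{0\})\ge1-\tau(p)$. This proves the claim for invertible $x$.

In general write $x=U|x|$ and put $x_k=U(|x|+1/k)$. Then $L(x_k)\ge L(x)$, and the claim passes to the limit by upper semicontinuity and Fatou's lemma.

\medskip
{\it Claim 2:} $c:=\|S-T\|\le2\theta$.

{\it Proof of Claim 2:} Assume $c>0$ and write $S-T=W|S-T|$. For $0<\gamma<c/2$ let $p\ne0$ be the spectral projection of $|S-T|$ for $[c-\gamma,c]$. Put $S_t=S+tWp$, where $|t+c|=c/2$. On $p$ the modulus of $S_t-T$ is at most $c/2+\gamma$, and on $1-p$ it is unchanged. Hence $S_t\in\mathcal B$ and
$$\|S_t-T\|_2^2\le\|S-T\|_2^2-\big(\tfrac34c^2-3c\gamma\big)\tau(p).$$
Also $\|S_t-S\|_1\le\frac32c\,\tau(p)$. Average (\ref{ekeland}) over $t$, use Claim 1, divide by $\tau(p)$ and let $\gamma\to0$. Since $c\le3\theta$ and $\eta\le\theta/20$, we obtain
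$$\tfrac38c^2\le\theta^2\log3+\tfrac32\eta c\le\big(\log3+\tfrac9{40}\big)\theta^2<\tfrac32\theta^2.$$
This proves Claim 2.

\medskip
Now fix $j$ and write $S-z_j=W|S-z_j|$. Let $p$ be the spectral projection of $|S-z_j|$ for $[0,r/3]$. For $|t|=r$ the element $S_t=S+tWp$ lies in $\mathcal B$ by Claim 2. We take means over this circle.

For $i\ne j$ the mean of $L(S_t-z_i)$ is at least $L(S-z_i)$, by (D2). For $0\le s\le r/3$ the mean of $\log|s+t|$ is $\log r\ge\log s+\log3$. So the mean of $L(S_t-z_j)$ is at least $L(S-z_j)+\tau(p)\log3$. The mean of $\|S_t-T\|_2^2$ is $\|S-T\|_2^2+r^2\tau(p)$. Therefore (\ref{ekeland}) gives
$$r^2\tau(p)\log3\le\big(\tfrac12+\tfrac1{20}\big)r^2\tau(p).$$
Thus $p=0$, that is, $|S-z_j|\ge r/3$.
\end{proof}

The next lemma is a variant of a classical estimate for the distance to the nilpotents (see \cite[Chapter 2]{Herrero}). We include a proof in order to control the order of nilpotency.

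\begin{lemma}\label{powers}
Suppose $x\in\M$ and $\|x^n\|\le C\rho^n$ for all $n\ge0$, where $\rho>0$. If $4^k>4C^2/3$, then there is $Q\in\M$ with $Q^k=0$ and $\|x-Q\|\le8\rho$.
\end{lemma}
\begin{proof}
Put $H=\sum_{n\ge0}(2\rho)^{-2n}x^{*n}x^n$. Then $1\le H\le4C^2/3$ and $x^*Hx\le4\rho^2H$, so $\|H^{1/2}xH^{-1/2}\|\le2\rho$. Let $E_j$ be the spectral projection of $H$ for $[4^{j-1},4^j)$, $j=1,\dots,k$. Then
$$\|E_{j+d}xE_j\|\le2^{-(j+d-1)}\cdot2\rho\cdot2^j=4\rho\,2^{-d}.$$
For fixed $d$ the same bound holds for $\sum_jE_{j+d}xE_j$. Summing over $d\ge0$, we see that $Q=\sum_{i<j}E_ixE_j$ is within $8\rho$ of $x$.
\end{proof}

\begin{theorem}\label{algebraic}
For each $0<\epsilon<1$ there is a polynomial $p_\epsilon\ne0$, of degree $O(\epsilon^{-2}\log(2/\epsilon))$, with the following property. For every tracial von Neumann algebra $\M$ and every contraction $T\in\M$ there is $A\in\M$ with $p_\epsilon(A)=0$ and $\|T-A\|\le\epsilon$.
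\end{theorem}
\begin{proof}
Divide the square $[-2,2]^2$ into congruent squares of side $\ell$, where $\epsilon/32\le\ell\le\epsilon/16$. Let $\lambda_1,\dots,\lambda_s$ be their centers and let $\Gamma$ be the union of their boundaries. Put $\theta=\epsilon/4$.

The length of $\Gamma$ is $O(1/\epsilon)$. Hence for some $m=O(\epsilon^{-4})$ there are $z_1,\dots,z_m$ such that every point of $\Gamma$ is within $\theta/(6\sqrt m)$ of some $z_j$. Take $S$ from Lemma \ref{holes}. Then $\|S-T\|\le\epsilon/2$ and $\|S\|<2$. By the Neumann series,
$$\|(S-z)^{-1}\|\le6\sqrt m/\theta,\qquad z\in\Gamma.$$
Let $e_i$ be the Riesz idempotent of $S$ for the $i$-th square. Integration over the boundary of this square gives $\|(S-\lambda_i)^ne_i\|\le C\ell^n$ for all $n\ge0$, where $C=O(\epsilon^{-2})$ depends only on $\epsilon$.

Let $P_i$ be the range projection of $e_1+\dots+e_i$, let $P_0=0$, and put $E_i=P_i-P_{i-1}$. Then $S$ is upper triangular with respect to the $E_i$. Since $(e_1+\dots+e_i)E_i=E_i$ and $E_ie_j=0$ for $j<i$, we have
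$$\big(E_i(S-\lambda_i)E_i\big)^n=E_i(S-\lambda_i)^nE_i=E_i(S-\lambda_i)^ne_iE_i.$$
By Lemma \ref{powers}, each diagonal block $E_iSE_i$ is within $8\ell\le\epsilon/2$ of an element $\lambda_iE_i+Q_i$ with $Q_i^k=0$. Here $k=O(\log(2/\epsilon))$ depends only on $\epsilon$. Let $A$ be obtained from $S$ by replacing the diagonal blocks with these elements. Then $\|T-A\|\le\epsilon$, and $A$ is annihilated by $p_\epsilon(z)=\prod_{i=1}^s(z-\lambda_i)^k$.
\end{proof}

\begin{remark}
The degree is optimal up to the logarithm. A normal contractive matrix can have about $\epsilon^{-2}$ eigenvalues that are $3\epsilon$-separated, and every matrix within $\epsilon$ of it has at least as many distinct eigenvalues.
\end{remark}

\section{An application: Quasidiagonal operators}

\begin{theorem}\label{DHS}
Every quasidiagonal operator on a separable Hilbert space is a norm limit of algebraic block-diagonal operators.
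\end{theorem}
\begin{proof}
By \cite{Halmos}, a quasidiagonal operator is a norm limit of block-diagonal ones. So it suffices to treat a contraction $\bigoplus T_n$, where the $T_n$ are matrices. Theorem \ref{algebraic} gives matrices $A_n$ with $\|T_n-A_n\|\le\epsilon$ and $p_\epsilon(A_n)=0$. Then $p_\epsilon(\bigoplus A_n)=0$.
\end{proof}

\section{The closure of the nilpotents in a II$_1$ factor}

In this section $\M$ is a II$_1$ factor and $\M^\omega$ is its tracial ultrapower. We want to approximate a given operator by one to which Proposition \ref{diagonalizable} applies. The difficulty is that the Brown measure is not norm continuous.

\subsection{Controlling the Brown measure}

The following lemma plays the role of \'Sniady's random regularization \cite{Sn}.

\begin{lemma}\label{regularization}
Let $X=(X_n)\in\M^\omega$. There are algebraic elements $A_m\in\M$ and indices $n(m)$ such that $\|A_m-X_{n(m)}\|\to0$ and $\mu_{A_m}\to\mu_X$ weakly.
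\end{lemma}
\begin{proof}
Choose $z_1,z_2,\dots$ such that the points $(z_i,u_X(z_i))$ are dense in the graph of $u_X$ over $\{u_X>-\infty\}$. Fix $m$. For $\theta>0$ apply Lemma \ref{holes} to each $X_n$ and to $z_1,\dots,z_m$. We obtain $S=(S_n)\in\M^\omega$. For $i\le m$, the generalized singular numbers satisfy $|s_t(S-z_i)-s_t(X-z_i)|\le2\theta$ and
$$s_t(S-z_i)\ge\max\Big\{s_t(X-z_i)-2\theta,\ \frac{\theta}{3\sqrt m}\Big\}\ge\frac{s_t(X-z_i)}{12\sqrt m}.$$
Since $L(x)=\int_0^1\log s_t(x)\,dt$, dominated convergence gives $u_S(z_i)\to u_X(z_i)$ as $\theta\to0$.

For fixed $\theta$, (D1) shows that $u_{S_n}(z_i)\to u_S(z_i)$ along $\omega$, and that $x\mapsto u_x(z_i)$ is norm continuous at $S_n$. Choose $\theta$, then $n(m)$, and then an algebraic $A_m$ close to $S_{n(m)}$ by Theorem \ref{algebraic}. In this way we arrange that $\|A_m-X_{n(m)}\|\to0$, that $A_m\to X$ in $\ast$-moments, and that $u_{A_m}(z_i)\to u_X(z_i)$ for every $i$.

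Let $\mu$ be a weak limit of a subsequence of $(\mu_{A_m})$. The logarithmic kernel is upper semicontinuous, so $u_\mu(z_i)\ge u_X(z_i)$ for all $i$. As $u_\mu$ is upper semicontinuous, the choice of the $z_i$ gives $u_\mu\ge u_X$ everywhere.

Conversely, for every disc $D$ we have, along the subsequence,
$$\int_Du_\mu=\lim\int_Du_{A_m}\le\int_Du_X,$$
by (D1) and Fatou's lemma. Hence $u_\mu=u_X$ almost everywhere, and $\mu=\mu_X$.
\end{proof}

\begin{lemma}\label{eigenvalues}
Let $T\in\M$, let $\lambda_1,\dots,\lambda_k\in\sigma(T)$ be distinct, and let $A_0$ be algebraic with $\|A_0-T\|\le2\delta$. Then there is a diagonalizable $A$ such that $\|A-T\|\le(3k+3)\delta$, all $\lambda_j$ belong to $\sigma(A)$, and $\mu_A$ is as close to $\mu_{A_0}$ in the weak topology as we wish.
\end{lemma}
\begin{proof}
As $\M$ is finite, $T-\lambda_j$ is not bounded below. So the spectral projection of $|A_0-\lambda_j|$ for $[0,3\delta]$ is nonzero. For every sufficiently small $\beta>0$ we can choose mutually orthogonal projections $q_j$ of trace $\beta$ under these spectral projections, as in Step 1 of Proposition \ref{diagonalizable}. Put $q=\sum q_j$ and
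$$A_1=A_0-\sum_j(A_0-\lambda_j)q_j.$$
Then $\|A_1-A_0\|\le3k\delta$ and $A_1q_j=\lambda_jq_j$.

Let $d$ be the degree of the minimal polynomial of $A_0$, and let $e$ be the join of the range projections of $A_0^iq$, $0\le i<d$. Then $\tau(e)\le dk\beta$, $e$ is invariant for $A_0$, and $(1-e)A_1=(1-e)A_0$. So $A_1$ is triangular with respect to $q$, $e-q$, $1-e$, and its last diagonal block is that of $A_0$.

Replace the middle block by an algebraic element within $\delta/2$ of it, using Theorem \ref{algebraic}. The result is algebraic. By (D3), its Brown measure differs from $\mu_{A_0}$ by at most $2\tau(e)$ in total variation. Finally, refine the triangular form to one with scalar diagonal blocks, and move the scalars on $1-q$ slightly so that all the scalars are distinct.
\end{proof}

Next we make the inequality in (J) strict at prescribed points of the spectrum. We use Popa's theorem \cite{Popa}: if $P$ is a II$_1$ factor and $B\subset P^\omega$ is a countably generated von Neumann subalgebra, then $P^\omega$ contains a Haar unitary free from $B$.

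\begin{lemma}\label{strict}
Let $T\in\M$, $\lambda_1,\dots,\lambda_k\in\sigma(T)$ and $\delta>0$. Suppose that $u_T(\lambda_j)>-\infty$ for all $j$. Then there is $X=(X_n)\in\M^\omega$ with $\|X_n-T\|\le\delta$ such that
\begin{itemize}
\item[(i)] $u_X\ge u_T$ on $\C$;
\item[(ii)] $u_X(z)=u_T(z)$ if $z\notin\sigma(T)$ and $\delta\|(T-z)^{-1}\|<1$;
\item[(iii)] $u_X(\lambda_j)>u_T(\lambda_j)$ for all $j$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\gamma=\delta/k$ and write $T-\lambda_j=W_j|T-\lambda_j|$. Let $p_j\ne0$ be the spectral projection of $|T-\lambda_j|$ for $[0,\gamma/3]$. Let $B_0$ be the von Neumann algebra generated by $T$ and the $W_j$. Choose successively Haar unitaries $U_j\in(p_j\M p_j)^\omega$ free from $p_jB_{j-1}p_j$, where $B_j$ is generated by $B_{j-1}$ and $U_j$. Put
$$X(\zeta)=T+\gamma\sum_j\zeta_jW_jU_j,\qquad X=X(1,\dots,1).$$
By freeness, the trace of a word in $U_j$, $U_j^*$ and elements of $B_{j-1}$ is determined by the trace on $B_{j-1}$. By induction, the joint distribution of $B_0,\zeta_1U_1,\dots,\zeta_kU_k$ does not depend on $\zeta\in\mathbb T^k$. So $u_X(z)$ is the mean of $L(X(\zeta)-z)$ over $\mathbb T^k$. Now (i) and (ii) follow from (D2), applied in one variable at a time.

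In the same way, $u_X(\lambda_j)$ is at least the mean over $\zeta_j\in\mathbb T$ of
$$L(T-\lambda_j+\gamma\zeta_jW_jU_j)=L(|T-\lambda_j|+\gamma\zeta_jU_j).$$
The last operator commutes with $p_j$. It equals $|T-\lambda_j|$ on $1-p_j$ and is bounded below by $2\gamma/3$ on $p_j$. Hence $u_X(\lambda_j)\ge u_T(\lambda_j)+\tau(p_j)\log2$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
An element $T$ of a II$_1$ factor belongs to $\overline{\Nil}$ if and only if it satisfies (J).
\end{theorem}
\begin{proof}
If $Q$ is nilpotent, then $\mu_Q=\delta_0$ and $u_Q(z)=\log|z|$. So (J) is necessary, by (D1).

Assume (J). By Lemma \ref{connected}, $K=\sigma(T)$ is connected and contains $0$. If $K=\{0\}$, then Lemma \ref{powers} applies with every $\rho>0$, and we are done. Otherwise fix $\epsilon>0$, and choose distinct $\lambda_1,\dots,\lambda_k\in K\setminus\{0\}$ such that the discs $D(\lambda_j,\epsilon)$ cover $K$. Choose $\delta>0$ such that $\delta_0=(3k+3)\delta$ satisfies
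$$\delta_0<\epsilon,\qquad\delta_0\|(T-z)^{-1}\|<1\quad\text{for } z\notin K_{\epsilon/2}.$$
Then every element within $\delta_0$ of $T$ has its spectrum in $K_{\epsilon/2}$. Take $X$ from Lemma \ref{strict}. By (J),
\begin{equation}\label{gX}
g_X\ge0,\qquad g_X=0\text{ off }K_{\epsilon/2},\qquad g_X(\lambda_j)>0.
\end{equation}
By Lemmas \ref{regularization} and \ref{eigenvalues} there are diagonalizable $A_n\in\M$ such that
$$\|A_n-T\|\le\delta_0,\qquad\{\lambda_1,\dots,\lambda_k\}\subset\sigma(A_n)\subset K_{\epsilon/2},\qquad\mu_{A_n}\to\mu_X.$$
For large $n$ we will construct a measure $\nu_n$ to which Proposition \ref{diagonalizable} applies, with $W_\infty(\mu_{A_n},\nu_n)\le6\epsilon$. This gives $\dist(T,\Nil)\le7\epsilon$ and proves the theorem.

Let $\chi$ be a smooth radial probability density that is positive exactly on $D(0,5\epsilon)$. Put $\Sigma=\{z:\epsilon\le\dist(z,K)\le2\epsilon\}$.

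\medskip
{\it Claim:} There is $c>0$ such that $g_X*\chi\ge c$ on $\overline{K_{2\epsilon}}$ and $\mu_X*\chi\ge c$ on $\Sigma$.

{\it Proof of Claim:} Both functions are continuous, so it suffices to prove that they are positive. Let $\dist(z,K)\le2\epsilon$. The disc $D=D(z,5\epsilon)$ contains some $\lambda_j$. Near $\lambda_j$ the function $g_X$ is subharmonic, so by (\ref{gX}) it has positive integral over small discs about $\lambda_j$. Hence $g_X*\chi(z)>0$.

Now let $z\in\Sigma$ and suppose that $\mu_X(D)=0$. Then $g_X$ is harmonic on the connected set $D\setminus\{0\}$. It vanishes near $z$, hence at $\lambda_j$, contrary to (\ref{gX}). The claim is proved.

\medskip
{\it Step 1: Construction of $\nu_n$.} The density $\rho_n=\mu_{A_n}*\chi$ is positive exactly on $\Omega_n=\sigma(A_n)+D(0,5\epsilon)$. This set contains $\overline{K_{2\epsilon}}$. We are going to correct $\rho_n$ on $\Sigma$.

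Let $V=\C\setminus\overline{K_{\epsilon/2}}$. The complement of $V$ is connected and contains $0$ and $\sigma(A_n)$. So for each $w\in\sigma(A_n)$ the function $\log((z-w)/z)$ has a single-valued branch on $V$. Thus $g_{A_n}=\re\Psi_n$ on $V$ with $\Psi_n$ holomorphic. By (\ref{gX}), $g_{A_n}\to0$ locally uniformly on $V$. After adding an imaginary constant on each component of $V$, we may assume that $\Psi_n\to0$ locally uniformly.

Take a smooth real function $\phi$ equal to $1$ on $K_\epsilon$ and to $0$ off $K_{2\epsilon}$. Let $h_n=(1-\phi)g_{A_n}$, understood to be $0$ on $K_\epsilon$. Then
$$\nabla^2h_n=4\re\partial\bar\partial\big((1-\phi)\Psi_n\big)=-4\re\partial(\Psi_n\bar\partial\phi)=2\pi\dv v_n,$$
where $v_n=-\frac1\pi\Psi_n\bar\partial\phi$ is regarded as a vector field. It is smooth, is supported in $\Sigma$, and tends to $0$ in $C^1$.

Since $\rho_n\to\mu_X*\chi$ uniformly, the Claim shows that for large $n$
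$$\rho_{n,t}:=\rho_n-t\dv v_n\ge c/2\quad\text{on }\Sigma,\qquad0\le t\le1.$$
Let $\nu_n$ be the probability measure with density $\rho_{n,1}$. This density is continuous and is positive exactly on $\Omega_n$.

\medskip
{\it Step 2: The distance from $\mu_{A_n}$ to $\nu_n$.} Clearly $W_\infty(\mu_{A_n},\rho_n)\le5\epsilon$. Since $\partial_t\rho_{n,t}+\dv v_n=0$, the flow of the vector field $v_n/\rho_{n,t}$ carries $\rho_n$ to $\nu_n$ in time $1$. (This is Moser's argument \cite{Moser}.) The flow moves each point by at most $2\|v_n\|_\infty/c$. So $W_\infty(\mu_{A_n},\nu_n)\le6\epsilon$ for large $n$.

\medskip
{\it Step 3: $\nu_n$ satisfies (J).} The function $u_{A_n}*\chi-h_n$ has Laplacian $2\pi\nu_n$ and equals $\log|z|$ near infinity. Therefore it is $u_{\nu_n}$.

Off $K_{2\epsilon}$ we have $h_n=g_{A_n}$, so $g_{\nu_n}=u_{A_n}*\chi-u_{A_n}$. This is nonnegative because $u_{A_n}$ is subharmonic. It vanishes off $\Omega_n$ by the mean value property.

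On $K_{2\epsilon}$ the functions $u_{\nu_n}$ converge uniformly to $u_X*\chi$. Since $\log|\cdot|*\chi\ge\log|\cdot|$, the Claim gives
$$u_X*\chi(z)-\log|z|\ge g_X*\chi(z)\ge c,\qquad z\in K_{2\epsilon}.$$
So for large $n$ we have $g_{\nu_n}\ge0$ on $K_{2\epsilon}$ as well. Thus $\nu_n$ satisfies (J).
\end{proof}

\begin{corollary}\label{examples}
Let $T$ be an element of a II$_1$ factor. Then $T\in\overline{\Nil}$ in each of the following cases:
\begin{itemize}
\item[(i)] $\mu_T=\delta_0$;
\item[(ii)] $\mu_T$ is rotation invariant and $\sigma(T)$ is a disc centered at $0$, as is the case for Voiculescu's circular operator.
\end{itemize}
\end{corollary}
\begin{proof}
In both cases $u_T(z)=\int\log\max\{|z|,|w|\}\,d\mu_T(w)$, and (J) follows.
\end{proof}

\end{document}
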